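\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{problem}[proposition]{Problem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Mixing for long progressions]{Mixing for progressions of arbitrary length in finite simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-abelian finite simple group. By work of Tao and Peluse, any three dense subsets of $G$ support about the expected number of progressions $(x,xg,xg^2)$. The same is proved here for progressions of every length $k$, when $G$ is an alternating group or a group of Lie type of rank at least a constant times $k^6$. The error term is a negative power of the least degree of a non-trivial representation of $G$. Moreover, $g$ may be restricted to any large normal subset.
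\end{abstract}
\maketitle

\section{Introduction}

A progression of length $k$ in a finite group $G$ is a sequence $x,xg,\ldots,xg^{k-1}$. For a non-empty normal subset $S$ of $G$, that is, a union of conjugacy classes, put
$$\eps_k(G,S)=\max\Big|\,\E_{x\in G,\,g\in S}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\E f_i\,\Big|,$$
where $\E$ denotes an average and the maximum is over all functions $f_i\colon G\to[-1,1]$. Write $\eps_k(G)=\eps_k(G,G)$. If this number is small, then for any dense subsets $A_0,\ldots,A_{k-1}$ of $G$ the number of progressions with $xg^i\in A_i$ for all $i$ is close to what it would be for random sets. Let $D(G)$ be the least degree of a non-trivial irreducible character of $G$.

Gowers \cite{Gowers} raised the question of mixing for progressions of length three in groups with $D(G)$ large, and Tao \cite{Tao} took it up for general lengths. For simple groups it reads as follows.

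\begin{problem}\label{problem}
Fix $k\geq 3$. Does $\eps_k(G)$ tend to $0$ as the order of the non-abelian finite simple group $G$ tends to infinity?
\end{problem}

The answer is positive for $k=3$. Tao \cite{Tao} treats $\SL(n,q)$ for bounded $n$, Peluse \cite{Peluse} the finite simple groups, and Bhangale, Harsha and Roy \cite{BHR} all finite groups with $D(G)\to\infty$. For $k=4$ Tao \cite{Tao} has a partial result: it concerns $\SL(2,q)$, the element $g$ is restricted to be diagonalizable over the field of $q$ elements, and the error term is not polynomial. To our knowledge $\eps_4(G)\to 0$ has not been established for any family of simple groups.

We solve Problem \ref{problem}, for every $k$, for alternating groups and for groups of Lie type of large rank. Throughout the paper $K$ is a sufficiently large absolute constant. The letters $c$ and $C$ denote positive constants which depend only on $k$ and may change from one formula to the next.

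\begin{theorem}\label{main}
Let $k\geq 2$. If $G$ is a non-abelian simple alternating group, or a finite simple group of Lie type of rank at least $Kk^6$, then $\eps_k(G)\leq C\cdot D(G)^{-c}$.
\end{theorem}

For $k\geq3$ this is best possible apart from the values of $c$ and $C$. Indeed, if $x$ and $xg$ lie in a subgroup of index $N$, then so does $xg^2$, whence $\eps_k(G)\geq N^{-2}(1-1/N)$. The groups in the theorem have proper subgroups of index at most $D(G)^8$, by Lemma \ref{facts} in the classical case.

The proof works one conjugacy class at a time, and gives a stronger statement. By a classical group $\mathrm{Cl}(n,q)$ we mean one of $\SL(n,q)$, $\mathrm{SU}(n,q)$, $\mathrm{Sp}(n,q)$ and $\Omega^{\epsilon}(n,q)$, where in the last case $q$ is odd if $n$ is odd.

\begin{theorem}\label{normal}
Let $k\geq 2$ and let $S$ be a normal subset of $G$ of size $|G|^{1-\eta}$.
\begin{enumerate}
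\item[(i)] If $G=\Alt(n)$ with $n\geq5$, then $\eps_k(G,S)\leq C(\eta+1/n)^c$.
\item[(ii)] If $G$ is $\mathrm{Cl}(n,q)$ or its quotient by a central subgroup, $n\geq Kk^6$ and $\eta\leq 1/(Kk^6)$, then $\eps_k(G,S)\leq Cq^{-cn}$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is the case $\eta=0$. To see this, note that the actions on points and on one-dimensional subspaces give $D(G)<n$ in (i) and $D(G)<q^{2n}$ in (ii). Part (ii) includes the setting of \cite{Tao}, where $G=\SL(n,q)$ with $n$ fixed and $q\to\infty$, as soon as $n\geq Kk^6$.

The passage to large conjugacy classes in classical groups is taken from the work of Mar\'oti and Pyber \cite{MP} on products of normal subsets. They merge small sets into large ones, pass to large conjugacy classes by bounding the number of classes, and finish with character estimates. Here the small pieces are commuting conjugates $H,H^g,H^{g^2},\ldots$ of a subgroup $H$, and these exist when the class of $g$ is large. We show that $f_0$ can be averaged over each piece, except for those near the two ends of the sequence, at little cost. The pieces are then merged into one large subgroup. The character bounds of M\"uller and Schlage-Puchta \cite{MSP} and of Larsen and Tiep \cite{LT} show that averaging over a random conjugate of this subgroup makes $f_0$ almost constant.

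The main new step is Proposition \ref{shift}, which justifies the averaging. Its proof uses three known devices: box norms \cite{Gowers2}, the simplification of one function at a time in decreasing order of the number of variables as in hypergraph removal \cite{Tao2}, and the replacement of a function by its dual, as in work of Peluse and Prendiville \cite{PP}. Other mixing theorems on direct powers, which we do not use, are due to Gowers and Viola \cite{GV} and to Bhangale, Khot, Liu and Minzer \cite{BKLM}.

The method needs room for many commuting conjugates. It does not decide Problem \ref{problem} for groups of Lie type of rank less than $Kk^6$, in particular for $\mathrm{PSL}(2,q)$ and $k=4$. We also do not know the best value of $c$ in Theorem \ref{main}.

\section{Box averages}

This section contains the inequalities needed for Proposition \ref{shift}. All random variables take finitely many values, and a function is called bounded if it takes values in $[-1,1]$.

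Let $\Phi$ be a function of finitely many independent random variables, and let $T$ be a non-empty set of these variables. Put
$$\|\Phi\|_T=\max\Big|\,\E\,\Phi\prod_{z\in T}u_z\,\Big|,$$
where $u_z$ runs over the bounded functions of the variables which do not involve $z$. Any product of bounded functions, each of which misses some variable in $T$, can be written as $\prod_{z \in T} u_z$.

Take an independent copy $z'$ of each $z\in T$. For $\omega\subseteq T$ let $\Phi^\omega$ be obtained from $\Phi$ by substituting $z'$ for $z$ for all $z\in\omega$. Put $\Box_T(\Phi)=\E\prod_{\omega\subseteq T}\Phi^\omega$. The following is standard.

\begin{lemma}\label{box}
If $\Phi$ is bounded, then $\|\Phi\|_T^{2^{|T|}}\leq\Box_T(\Phi)\leq\|\Phi\|_T$.
\end{lemma}

\begin{proof}
For the first inequality apply the Cauchy--Schwarz inequality once for each $z\in T$. Each application duplicates $z$ and removes the factors coming from $u_z$. For the second, fix the values of the copies $z'$. Then every $\Phi^\omega$ with $\omega\neq\emptyset$ is a bounded function missing a variable in $T$.
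\end{proof}

Part (i) of the next lemma is due to Gowers \cite{Gowers}.

\begin{lemma}\label{quasi}
Let $H$ be a non-trivial finite group and $D=D(H)$. Let all variables below be independent and uniform in $H$.
\begin{enumerate}
\item[(i)] If $\Psi$ is a bounded function on $H$, then
$$\E\,\Psi(ab)\Psi(a'b)\Psi(ab')\Psi(a'b')\leq\E\,\Psi(x)\Psi(x')+1/D.$$
\item[(ii)] If $\Psi$ is a bounded function on $H^2$, then
$$\E\,\Psi(asb,a's^{-1}b')\,\Psi(atb,a't^{-1}b')\leq\E\,\Psi(x,y)\Psi(x',y)+1/D.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of (i) is the sum of the fourth powers of the singular values of the matrix $(\Psi(ab)/|H|)_{a,b}$. Their squares have sum at most $1$. The constant functions contribute the singular value $|\E\Psi|$. On the functions of mean zero every singular value has multiplicity at least $D$, so its square is at most $1/D$. The left side is therefore at most $(\E\Psi)^4+1/D$, which gives (i).

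For (ii) put $x=asb$, $y=a's^{-1}b'$ and $p=ts^{-1}$. Then $x,y,p,a,b'$ are independent and uniform, and the left side is
$$\E\,\Psi(x,y)\,\Psi(apa^{-1}x,\;y\,b'^{-1}p^{-1}b').$$
The average over $p,a,b'$ is a convolution operator defined by a class function on $H^2$. Its eigenvalues are the numbers $\E_p\,\chi(p)\overline{\psi(p)}/(\chi(1)\psi(1))$ with $\chi,\psi\in\mathrm{Irr}(H)$. By orthogonality, those not belonging to the constant functions lie in $[0,D^{-2}]$. So the left side is at most $(\E\Psi)^2+D^{-2}$. Finally $(\E\Psi)^2\leq\E_y(\E_x\Psi(x,y))^2$.
\end{proof}

\section{Shifted products}

We now prove a mixing statement in direct powers of a group. Put $W=3k^3$.

Let $H$ be a non-trivial finite group and $D=D(H)$. Let $\alpha_v$ and $\beta_v$ $(v\in\mathbb{Z})$ be independent random elements of $H$ which are uniform for $|v|\leq W$. Let $J$ be a finite set of integers containing all $v$ with $|v|\leq W$. For $0\leq i<k$ put
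$$X_i=(\alpha_v\beta_{v+i})_{v\in J}\in H^J.$$
For fixed $i$ the coordinates of $X_i$ are independent, and those with $|v|\leq W$ are uniform. Let $\widetilde X_0$ be obtained from $X_0$ by replacing coordinate $0$ with a new independent uniform element. For a tuple $F=(F_0,\ldots,F_{k-1})$ of bounded functions on $H^J$ put
$$\Lambda(F)=\E\prod_{i=0}^{k-1}F_i(X_i),\qquad
\widetilde\Lambda(F)=\E\,F_0(\widetilde X_0)\prod_{i=1}^{k-1}F_i(X_i),$$
and $\delta(F)=|\Lambda(F)-\widetilde\Lambda(F)|$. Thus $\widetilde\Lambda(F)$ is the value of $\Lambda$ after $F_0$ has been averaged over coordinate $0$.

\begin{proposition}\label{shift}
We have $\delta(F)\leq CD^{-c}$.
\end{proposition}

The functions $F_i$ will be broken into factors which depend on fewer and fewer coordinates near $0$. For $r\geq0$ put
$$I_r=\{v\in\mathbb{Z}:|v|\leq k\cdot\min(r,2k^2)\}.$$
For $A\subseteq I_r$, a function on $H^J$ has type $(r,A)$ if it does not depend on the coordinates in $I_r\setminus A$. An $r$-system is a tuple $F$ together with factorizations
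$$F_i=\prod_{A\subseteq I_r,\ |A|\leq r}\varphi_{i,A}\qquad(0\leq i<k),$$
where $\varphi_{i,A}$ is bounded and has type $(r,A)$. For $r\geq1$ we call $\varphi_{i,A}$ critical if $|A|=r$ and $A\subseteq I_{r-1}$. When box averages of $F_i$ or of its factors are formed, the variables are the coordinates of $X_i$. Put $M=4^{2k^2}$.

\begin{lemma}\label{control}
If $\varphi=\varphi_{i,A}$ is a critical factor of an $r$-system $F$, then both $|\Lambda(F)|^M$ and $|\widetilde\Lambda(F)|^M$ are at most $\|\varphi\|_A+M/D$.
\end{lemma}

\begin{proof}
Observe that every factor of $F_i$ other than $\varphi$ misses some coordinate in $A$. We first consider $\Lambda(F)$.

Let $r>2k^2$. Choose elements $v_j\in A$, one for each $j\neq i$, at mutual distance at least $2k$. Take new independent uniform elements $s_j\in H$ and make the substitutions
$$\alpha_{v_j}\mapsto\alpha_{v_j}s_j,\qquad\beta_{v_j+j}\mapsto s_j^{-1}\beta_{v_j+j}\qquad(j\neq i).$$
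These preserve the joint distribution of $X_0,\ldots,X_{k-1}$. Afterwards $X_j$ does not involve $s_j$. So if $\Phi$ denotes the function $F_i(X_i)$ after the substitutions and $T=\{s_j:j\neq i\}$, then $|\Lambda(F)|^{2^{k-1}}\leq\Box_T(\Phi)$ by Lemma \ref{box}.

The variable $s_j$ occurs in exactly two coordinates of $X_i$, those with indices $v_j$ and $v_j+j-i$. These pairs of indices are disjoint for different $j$, and the two coordinates are
$$\alpha_{v_j}s_j\beta_{v_j+i}\qquad\text{and}\qquad\alpha_{v_j+j-i}\,s_j^{-1}\beta_{v_j+j}.$$
The four variables $\alpha$, $\beta$ shown here are uniform and occur nowhere else in $X_i$. In $\Box_T(\Phi)$ fix everything except these four variables, $s_j$ and the copy of $s_j$. What remains has the form of the left side of Lemma \ref{quasi}(ii). Hence, at the cost of adding $1/D$, we may replace the two coordinates by independent uniform variables and duplicate coordinate $v_j$ instead of $s_j$. Do this for each $j\neq i$ in turn. With $B=\{v_j:j\neq i\}$ we get
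$$|\Lambda(F)|^{2^{k-1}}\leq\Box_B(F_i)+k/D\leq\|F_i\|_B+k/D\leq\|\varphi\|_A+k/D.$$
The last step uses $B\subseteq A$ and the first sentence of the proof.

Now let $r\leq2k^2$. Let $T$ consist of the $2r$ variables $\alpha_v$ and $\beta_{v+i}$ with $v\in A$. We claim that every factor $\varphi_{j,B}(X_j)$ other than $\varphi(X_i)$ misses a variable in $T$. This is clear if $j=i$. If $j\neq i$, then $A\cup(A+i-j)$ has more than $r$ elements, and it lies in $I_r$ because $A\subseteq I_{r-1}$. So there is $v\in A$ with $v\in I_r\setminus B$ or $v+i-j\in I_r\setminus B$. The factor then misses $\alpha_v$ or $\beta_{v+i}$, respectively. This proves the claim.

Lemma \ref{box} now gives $|\Lambda(F)|^{4^r}\leq\Box_T(\varphi(X_i))$. The variables $\alpha_v$ and $\beta_{v+i}$ enter $X_i$ only through their product. For each $v\in A$ in turn, fix everything except these two variables and their copies, and apply Lemma \ref{quasi}(i). We obtain
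$$|\Lambda(F)|^{4^r}\leq\Box_A(\varphi)+r/D\leq\|\varphi\|_A+r/D.$$
Since $|\Lambda(F)|\leq1$, the assertion about $\Lambda(F)$ follows in both cases.

We turn to $\widetilde\Lambda(F)$. Suppose that $i\neq0$ or $0\notin A$. Fix the value of the new coordinate of $\widetilde X_0$ so that the absolute value of the expectation does not decrease. This gives $|\widetilde\Lambda(F)|\leq|\Lambda(F')|$ for an $r$-system $F'$ with the same critical factor $\varphi$, and the previous argument applies.

Finally let $i=0$ and $0\in A$. The conditional expectation of $\prod_{j\geq1}F_j(X_j)$ given $\widetilde X_0$ is a bounded function which misses coordinate $0$. As $\widetilde X_0$ and $X_0$ have the same distribution, $|\widetilde\Lambda(F)|\leq\|\varphi\|_A$.
\end{proof}

\begin{lemma}\label{replace}
Let $\varphi_{i,A}$ be a critical factor of an $r$-system $F$. Then there is an $r$-system $F'$ in which this factor is $1$, the other critical factors are unchanged, and
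$$\delta(F)\leq2\,(\delta(F')+M/D)^{1/(2M)}.$$
\end{lemma}

\begin{proof}
Keep all the other factors fixed. As a function of $\varphi=\varphi_{i,A}$, the difference $\Lambda-\widetilde\Lambda$ has the form $\E\,\varphi(X_i)\Theta(X_i)$. Here $\Theta$ has type $(r,A)$, and it is a difference of two conditional expectations of bounded random variables. So $\theta=\Theta/2$ is bounded, and $\E\,\Theta^2\geq\delta(F)^2$.

If $\varphi$ is replaced by $\theta$, then $\Lambda-\widetilde\Lambda$ becomes $\E\,\Theta^2/2$. So one of $|\Lambda|$ and $|\widetilde\Lambda|$ is then at least $\delta(F)^2/4$, and Lemma \ref{control} gives
$$(\delta(F)^2/4)^M\leq\|\theta\|_A+M/D.$$
Choose functions $u_v$ $(v\in A)$ attaining the maximum in the definition of $\|\theta\|_A$. By fixing the coordinates in $I_r\setminus A$, on which $\theta$ does not depend, we may assume that $u_v$ has type $(r,A\setminus\{v\})$. Replace $\varphi$ by $\prod_{v\in A}u_v$ and absorb $u_v$ into the factor $\varphi_{i,A\setminus\{v\}}$. The resulting system $F'$ has $\delta(F')=2\|\theta\|_A$.
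\end{proof}

\begin{proof}[Proof of Proposition \ref{shift}]
For $r=4k^3+1$ we have $|I_r|=r$, so $F$ is an $r$-system in a trivial way. Given an $r$-system with $r\geq1$, use Lemma \ref{replace} to make all its critical factors equal to $1$. Every other factor $\varphi_{i,A}$ has type $(r-1,A\cap I_{r-1})$ with $|A\cap I_{r-1}|\leq r-1$. Collecting factors of the same type, we obtain an $(r-1)$-system.

After a number of applications of Lemma \ref{replace} which is bounded in terms of $k$, we reach a $0$-system $F^*$. Since $I_0=\{0\}$, the function $F_0^*$ does not depend on coordinate $0$, and so $\delta(F^*)=0$. Working backwards through the inequalities of Lemma \ref{replace} gives $\delta(F)\leq CD^{-c}$.
\end{proof}

\section{Commuting conjugates}

Proposition \ref{shift} is now transferred to progressions whose ratio lies in a single conjugacy class. Put $w=2W+k$, so that $w\leq7k^3$. For a subgroup $L$ of a finite group $G$ put
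$$\tau(L)=\max_{1\neq\chi\in\mathrm{Irr}(G)}\ \E_{l\in L}\frac{\chi(l)}{\chi(1)}.$$

\begin{lemma}\label{tower}
Let $G$ be a finite group, $g\in G$ and $h>w$ an integer. Let $H$ be a non-trivial subgroup whose conjugates $H_v=g^{-v}Hg^v$ $(0\leq v<h)$ centralize one another. Let $L$ be the product of the $h-w$ subgroups $H_v$ with $W+k\leq v<h-W$. Then
$$\eps_k(G,g^G)\leq C\big(\tau(L)^{1/2}+h\,D(H)^{-c}\big).$$
\end{lemma}

\begin{proof}
Let $y$ and $z$ be independent and uniform in $G$. Then $yz$ and $z^{-1}gz$ are independent and uniform in $G$ and in $g^G$. So the average to be estimated is
$$\lambda(f_0,\ldots,f_{k-1})=\E_{y,z}\prod_{i=0}^{k-1}f_i(yg^iz).$$
We have
$$\lambda(f_0,\ldots,f_{k-1})-\prod_i\E f_i=\sum_{i=0}^{k-1}\Big(\prod_{j<i}\E f_j\Big)\lambda(f_i-\E f_i,f_{i+1},\ldots,f_{k-1},1,\ldots,1).$$
It is therefore enough to bound $|\lambda|$ for bounded functions with $\E f_0=0$.

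Let $J=\{0,\ldots,h-1\}$. The map $X=(x_v)_{v\in J}\mapsto[X]=\prod_{v \in J} g^{-v}x_vg^v$ is a homomorphism from $H^J$ to $G$. Let $\alpha_v$ and $\beta_v$ be independent and uniform in $H$ for $k\leq v<h$, and equal to $1$ for all other $v$. With $X_i$ as in the previous section,
$$[\alpha]\,g^i\,[\beta]=[X_i]\,g^i\qquad(0\leq i<k).$$
Substituting $y[\alpha]$ for $y$ and $[\beta]z$ for $z$, we get
$$\lambda=\E_{y,z}\,\E\prod_{i=0}^{k-1}F_i(X_i),\qquad\text{where }F_i(X)=f_i(y[X]g^iz).$$

Fix $y$ and $z$. If $W+k\leq v<h-W$, then the variables with index within distance $W$ of $v$ are uniform. So Proposition \ref{shift}, with the indices translated by $v$, allows us to average the first function over coordinate $v$. Do this for all such $v$ in succession. The total error is at most $ChD(H)^{-c}$, and $F_0(X)$ becomes $\E_{l\in L}f_0(yl[X]z)$. Since $[X_0]z$ is uniform and independent of $y$, it follows that
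$$|\lambda|\leq\E_{y,z}\big|\E_{l\in L}f_0(ylz)\big|+ChD(H)^{-c}.$$
By the Cauchy--Schwarz inequality, the square of the first term is at most
$$\E_{y,z}\big(\E_{l\in L}f_0(ylz)\big)^2=\E_{x,z\in G,\,l\in L}\,f_0(x)f_0(xz^{-1}lz).$$
The distribution of $z^{-1}lz$ is a class function, and convolution with it has eigenvalues $\E_{l\in L}\chi(l)/\chi(1)$. As $\E f_0=0$, the last expression is at most $\tau(L)$.
\end{proof}

\section{Large conjugacy classes}

Next we reduce Theorem \ref{normal} to suitable conjugacy classes. The starting point is the inequality
\begin{equation}\label{average}
\eps_k(G,S)\leq\E_{g\in S}\,\eps_k(G,g^G),
\end{equation}
which is immediate from the definition.

For $g\in\Sym(n)$ let $t(g)$ be the number of cycles of $g$, counting fixed points.

\begin{lemma}\label{cycles}
If $S\subseteq\Alt(n)$ has size $|\Alt(n)|^{1-\eta}$, then $\E_{g\in S}\,t(g)\leq2\eta n+O(\sqrt n)$.
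\end{lemma}

\begin{proof}
Put $x=\lceil\sqrt n\rceil$. The average of $x^{t(g)}$ over $\Sym(n)$ is $\binom{n+x-1}{n}\leq(n+1)^x$. Also $n!/|S|\leq2n^{\eta n}$. By Jensen's inequality,
$$x^{\E_{g\in S}t(g)}\leq\E_{g\in S}\,x^{t(g)}\leq2n^{\eta n}(n+1)^x.$$
Now take logarithms.
\end{proof}

Let $G=\mathrm{Cl}(n,q)$, so that $|G|\leq q^{n^2}$. Its natural module $V$ has dimension $n$ over the field $\F$, which has $q^2$ elements in the unitary case and $q$ elements otherwise. Part (i) below follows from a theorem of Liebeck and Pyber \cite[Theorem 1.1]{LP}, and part (ii) from the bounds of Landazuri and Seitz \cite{LaS}.

\begin{lemma}\label{facts}
There is an absolute constant $a$ such that the following hold for $G=\mathrm{Cl}(n,q)$ with $n\geq a$.
\begin{enumerate}
\item[(i)] $G$ has at most $q^{an}$ conjugacy classes. In particular, at most $q^{an}N$ elements of $G$ lie in classes of size at most $N$.
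\item[(ii)] $D(G)\geq q^{n/4}$.
\end{enumerate}
\end{lemma}

For $g\in G$ let $d(g)$ be the largest dimension of an eigenspace of $g$ over the algebraic closure of $\F$.

\begin{lemma}\label{reduction}
It suffices to prove Theorem \ref{normal}(ii) when $G=\mathrm{Cl}(n,q)$ and $S=g^G$ with $d(g)\leq n/(10w)$, with no assumption on $\eta$.
\end{lemma}

\begin{proof}
Functions and normal subsets on a central quotient can be pulled back to $\mathrm{Cl}(n,q)$, and this does not increase $\eta$. So let $G=\mathrm{Cl}(n,q)$.

Let $g\in G$ and $d=d(g)$. The centralizer of $g$ in the corresponding algebraic group has dimension at least $d(d-1)/2-1$. This follows from the Jordan decomposition, since a unipotent element with $d$ Jordan blocks has centralizer of dimension at least $d(d-1)/2$ in a general linear, symplectic or orthogonal group \cite[Chapters 3 and 4]{LSe}. A connected linear algebraic group over the field of $q$ elements, of dimension $e$ and rank at most $n$, has at least $q^{e-n}$ rational points. Hence $|C_G(g)|\geq q^{d^2/2-O(n)}$ with an absolute implied constant.

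By Lemma \ref{facts}(i), the number of $g\in G$ with $d(g)>n/(10w)$ is therefore at most
$$|G|\,q^{-n^2/(200w^2)+O(n)}\leq|G|\,q^{-n^2/(400w^2)},$$
because $n\geq Kk^6$. On the other hand $|S|\geq|G|q^{-\eta n^2}\geq|G|q^{-n^2/(800w^2)}$. So these elements form a proportion at most $q^{-n}$ of $S$, and the lemma follows from \eqref{average}.
\end{proof}

\section{Alternating groups}

Let $G=\Alt(n)$. In this section part (i) of Theorem \ref{normal} is established.

The following is a consequence of \cite[Theorem B]{MSP} and the fact that a non-linear irreducible character of $\Sym(n)$ has degree at least $n-1$ for $n\geq5$.

\begin{lemma}[M\"uller, Schlage-Puchta]\label{MSP}
There is an absolute constant $b$ with $0<b\leq1$ such that the following holds for all sufficiently large $n$. If $\sigma\in\Sym(n)$ has $f$ fixed points and $\psi\in\mathrm{Irr}(\Sym(n))$ is non-linear, then $|\psi(\sigma)|/\psi(1)\leq((f+1)/n)^b$.
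\end{lemma}

\begin{lemma}\label{alt}
For every $g\in G$ we have $\eps_k(G,g^G)\leq C(t(g)/n)^c$.
\end{lemma}

\begin{proof}
Put $\rho=t(g)/n$. We may assume that $\rho$ is small in terms of $k$. Then $n\geq1/\rho$ is large. Let $c_0\leq1$ be a value of $c$ for which Lemma \ref{tower} holds, and put $h=\lceil\rho^{-c_0/4}\rceil$. Thus $h>w$.

Cut the cycles of $g$ into as many disjoint segments of $h$ consecutive points as possible. The number $m$ of segments satisfies $n/h-t(g)\leq m\leq n/h$. In particular $m\geq n/(2h)\geq\rho^{-1/2}+1$. Let $\Omega$ be the set of initial points of the segments and let $H=\Alt(\Omega)$. The sets $\Omega g^v$ $(0\leq v<h)$ are disjoint, so Lemma \ref{tower} applies. Since $D(H)=m-1$, we have
$$hD(H)^{-c_0}\leq2\rho^{c_0/4}.$$

The subgroup $L$ of Lemma \ref{tower} is a direct product of $h-w$ alternating groups of degree $m$. The average number of fixed points of an element of $L$ is
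$$n-(h-w)m+(h-w)\leq h\,t(g)+wn/h+h\leq C\rho^{c_0/4}n.$$
Let $1\neq\chi\in\mathrm{Irr}(G)$, and let $\psi\in\mathrm{Irr}(\Sym(n))$ lie over $\chi$. A transposition normalizes $L$, so $\chi/\chi(1)$ and $\psi/\psi(1)$ have the same average over $L$. Lemma \ref{MSP} and Jensen's inequality give $\tau(L)\leq C\rho^{bc_0/4}$. Now apply Lemma \ref{tower}.
\end{proof}

We may take $c\leq1$ in Lemma \ref{alt}. By \eqref{average}, Jensen's inequality and Lemma \ref{cycles},
$$\eps_k(G,S)\leq C\big(\E_{g\in S}\,t(g)/n\big)^c\leq C(\eta+n^{-1/2})^c.$$
After adjusting the constants this is Theorem \ref{normal}(i).

\section{Classical groups}

It remains to prove part (ii) of Theorem \ref{normal}. By Lemma \ref{reduction} we may take $G=\mathrm{Cl}(n,q)$ with $n\geq Kk^6$, and $S=g^G$ with $d(g)\leq n/(10w)$. Put $m=\lfloor n/(100w)\rfloor$.

\begin{lemma}\label{frame}
There is a subgroup $H\cong\SL(m,\F)$ of $G$ whose conjugates $g^{-v}Hg^v$ $(0\leq v\leq w)$ centralize one another.
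\end{lemma}

\begin{proof}
First let $G$ be unitary, symplectic or orthogonal. Let $(\ ,\ )$ be the non-degenerate form on $V$, linear in the first argument, and in the orthogonal case let $Q$ be the quadratic form. We construct singular vectors $e_1,e_1',\ldots,e_m,e_m'$ such that
\begin{equation}\label{pairs}
(g^je_r,e_s)=(g^je_r',e_s')=0,\qquad(g^je_r,e_s')=\delta_{rs}\delta_{j0}\qquad(|j|\leq w).
\end{equation}
Suppose that fewer than $m$ pairs have been chosen. Let $Z$ be the span of their images under the $g^j$ with $|j|\leq2w$. Then $\dim Z\leq10wm\leq n/10$.

Consider the vectors $e\in Z^\perp$ such that $(g^je,e)=0$ for $0\leq j\leq2w$, and $Q(e)=0$ in the orthogonal case. These conditions amount to at most $4w+2$ homogeneous quadratic equations over the field of $q$ elements. By Warning's second theorem \cite[Theorem 6.11]{LN} they have at least
$$|Z^\perp|\,q^{-(8w+4)}\geq|\F|^{9n/10-12w}$$
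solutions.

If the vectors $g^je$ $(|j|\leq2w)$ are linearly dependent modulo $Z$, then $g^{-2w}p(g)e\in Z$ for some non-zero polynomial $p$ of degree at most $4w$. Since $\dim\ker p(g)\leq4w\,d(g)\leq2n/5$, the number of such $e$ is at most
$$|\F|^{4w+1}\cdot|Z|\cdot|\F|^{2n/5}\leq|\F|^{n/2+4w+1}.$$
This is less than the number of solutions. So we can choose a solution $e$ for which these vectors are independent modulo $Z$. There is then a vector $u\in Z^\perp$ with $(g^je,u)=\delta_{j0}$ for $|j|\leq2w$.

Put $e'=u+\sum_{t=0}^w\lambda_tg^te$ with $\lambda_t\in\F$. For any choice of the $\lambda_t$ we have $(g^je,e')=\delta_{j0}$ for $|j|\leq w$, and the conditions in \eqref{pairs} linking $e,e'$ to the earlier pairs hold. For $1\leq j\leq w$,
$$(g^je',e')=(g^ju,u)\pm\overline{\lambda_j},$$
where the bar is trivial unless $G$ is unitary. Choose $\lambda_j$ to make this zero. The conditions for negative $j$ follow by symmetry. In the orthogonal case $Q(e')=Q(u)+\lambda_0$, and in the unitary case $(e',e')=(u,u)+\lambda_0+\overline{\lambda_0}$. So $\lambda_0$ can be chosen to make $e'$ singular; in the symplectic case nothing is required. This gives the next pair.

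The span $U$ of the $m$ pairs is non-degenerate, and it is orthogonal to $g^jU$ for $1\leq|j|\leq w$. Let $H=\SL(m,\F)$ act naturally on $\langle e_1,\ldots,e_m\rangle$, dually on $\langle e_1',\ldots,e_m'\rangle$, and trivially on $U^\perp$. This is a perfect group of isometries, so it lies in $G$. The conjugates in question are supported on mutually orthogonal non-degenerate subspaces, so they centralize one another.

Now let $G=\SL(n,q)$. Here we take $e_r\in V$ and $e_r'\in V^*$, and require only that $e_s'(g^je_r)=\delta_{rs}\delta_{j0}$ for $|j|\leq w$. Let $Z$ be the span of the $g^je_r$ $(|j|\leq2w)$ for the vectors already chosen. The count above gives a vector $e$ such that the $g^je$ $(|j|\leq2w)$ are independent modulo $Z$, and such that those with $|j|\leq w$ are annihilated by the earlier $e_s'$. Choose $e'$ vanishing on $Z$ with $e'(g^je)=\delta_{j0}$ for $|j|\leq w$.

Let $H$ act as $\SL(m,q)$ on $\langle e_1,\ldots,e_m\rangle$ and trivially on the common kernel of the $e_s'$. If $x$ and $y$ belong to conjugates of $H$ with different indices $v$, then $(x-1)(y-1)=(y-1)(x-1)=0$. So $x$ and $y$ commute.
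\end{proof}

The last ingredient is \cite[Theorem A]{LT}.

\begin{lemma}[Larsen, Tiep]\label{LT}
There is an absolute constant $\gamma>0$ such that
$$|\chi(x)|\leq\chi(1)^{1-\gamma\log|x^G|/\log|G|}$$
for every finite quasisimple group $G$ of Lie type, every $\chi\in\mathrm{Irr}(G)$ and every $x\in G$.
\end{lemma}

\begin{lemma}\label{large}
The subgroup $H$ of Lemma \ref{frame} satisfies $\tau(H)\leq2q^{-cn}$ and $D(H)\geq q^{cn}$.
\end{lemma}

\begin{proof}
We have $m\geq n/(200w)$, so the second assertion follows from Lemma \ref{facts}(ii) applied to $H$.

Also $|H|\geq q^{m^2/2}$. By Lemma \ref{facts}(i), the proportion of elements of $H$ whose conjugacy class in $G$ has size at most $q^{m^2/4}$ is at most $q^{an-m^2/4}$. This is at most $q^{-n}$ since $n\geq Kk^6$. For every other $x\in H$ and every $1\neq\chi\in\mathrm{Irr}(G)$, Lemmas \ref{LT} and \ref{facts}(ii) give
$$|\chi(x)|/\chi(1)\leq\chi(1)^{-\gamma m^2/(4n^2)}\leq q^{-cn}.$$
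Averaging over $H$ gives the first assertion.
\end{proof}

Apply Lemma \ref{tower} with $h=w+1$. Then $L$ is a conjugate of $H$, and Lemma \ref{large} yields $\eps_k(G,g^G)\leq Cq^{-cn}$. Theorem \ref{normal}, and with it Theorem \ref{main}, is now proved.

\end{document}
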